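\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\oB}{\overline{\mathcal B}{}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
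\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\asc}{\mathrm{asc}}
\newcommand{\cro}{\mathrm{cr}}

\title{The Broadhurst--Kreimer series\\ and the cohomology of $\GL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goncharov related multiple zeta values of depth $n$ to the cohomology of $\GL_n(\Z)$ with coefficients in symmetric powers. This cohomology was computed for $n\le4$ by Goncharov and Horozov. We show that, summed over all $n$, it is a free module over its part of polynomial degree zero, and we find all generators in the range of degrees relevant to multiple zeta values. They occur only for $n=1,2,4$, and they are counted exactly by the denominator of the Broadhurst--Kreimer series.
\end{abstract}
{\bf Subjclass[2020]:} 11M32, 11F75, 11F70, 11F11.

\section{Introduction}

This paper concerns the role of cusp forms among the multiple zeta values
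\[\zeta(k_1,\ldots,k_n)=\sum_{0<m_1<\cdots<m_n}m_1^{-k_1}\cdots m_n^{-k_n}\]
of large depth $n$. Gangl, Kaneko and Zagier \cite{GKZ} attached a relation among double zeta values to each cusp form for $\SL_2(\Z)$, and introduced double Eisenstein series to explain it. Bachmann and Tasaka \cite{BT} showed that in every depth the Fourier expansion of multiple Eisenstein series is governed by the Goncharov coproduct (see \cite{BKM,BB} for recent developments). One question behind this work is which automorphic forms enter the theory as the depth grows.

The expected answer is due to Broadhurst and Kreimer \cite{BK}. Let $\cS_k$ be the space of cusp forms of weight $k$ for $\SL_2(\Z)$, and put $\mathbb O=x^3/(1-x^2)$ and $\mathbb S=\sum_k\dim\cS_k\,x^k$. Their conjecture says that multiple zeta values modulo $\zeta(2)$, graded by weight ($x$) and depth ($y$), have the generating series
\begin{equation}\label{BK}
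\frac1{1-\mathbb O\,y+\mathbb S\,y^2-\mathbb S\,y^4}.
\end{equation}
In Brown's homological form \cite{Br}, the depth-graded Lie algebra has $H_1$ of size $\mathbb Oy+\mathbb Sy^4$, $H_2$ of size $\mathbb Sy^2$, and no higher homology. Thus cusp forms should occur exactly twice, and nothing new should happen after depth four.

Goncharov \cite{G1,G2} discovered that his coproduct links the depth $n$ part of this homology with $\Gamma_n=\GL_n(\Z)$. With $\St_n$ the rational Steinberg module, the groups in question are
\begin{equation}\label{defB}
\cB^k_{n,d}=H_d(\Gamma_n,\St_n\otimes\Sym^k\Q^n)\cong H^{\binom n2-d}(\Gamma_n,\Sym^k\Q^n\otimes{\det}^{n-1}),
\end{equation}
the isomorphism being Borel--Serre duality \cite{BS,PS}. The counterpart of $H_i$ in weight $n+k$ and depth $n$ is $\cB^k_{n,n-i}$, so the relevant range is $d<n$. These groups were computed for $n=2,3$ by Goncharov and, at his suggestion, for $n=4$ by Horozov \cite{Ho} (see also \cite{BD,Ho2}).

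We treat all $n$. The space $\cB^0=\bigoplus_{n,d}\cB^0_{n,d}$ is a Hopf algebra \cite{AMP,BCGP}, and $\cB^k=\bigoplus_{n,d}\cB^k_{n,d}$ is a module over it. Let $\cB^0_+$ be the augmentation ideal and put $\oB^k=\cB^k/\cB^0_+\cB^k$. Our main result, proved in Section 4.3, is the following.

\begin{theorem}\label{main}
For $k\ge1$ the $\cB^0$-module $\cB^k$ is free, and for all $n\ge1$ and $d<n$ we have
\[\dim\oB^k_{n,d}=\begin{cases}
1&\text{if $(n,d)=(1,0)$ and $k$ is even},\\
\dim\cS_{k+2}&\text{if $(n,d)=(2,0)$},\\
\dim\cS_{k+4}&\text{if $(n,d)=(4,3)$},\\
0&\text{otherwise}.
\end{cases}\]
In particular,
\[1+\sum_{k,n\ge1}\ \sum_{d<n}(-1)^{n-d}\dim\oB^k_{n,d}\,x^{n+k}y^n=1-\mathbb O\,y+\mathbb S\,y^2-\mathbb S\,y^4 .\]
\end{theorem}

So Brown's prediction holds, degree by degree and in every depth, on the side of arithmetic groups. Cusp forms on $\GL_r$ with $r\ge3$ contribute no generator in this range, and neither do Eisenstein series built from two or more cusp forms of rank at least two.

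Theorem \ref{main} is unconditional, but it is not a proof of \eqref{BK} for multiple zeta values. To describe what it does give, consider the bar complex whose term of degree $m$ is
\begin{equation}\label{bar}
\bigoplus_{\Z^n=L_1\oplus\cdots\oplus L_m,\ L_i\ne0}\St(L_1)\otimes\cdots\otimes\St(L_m),
\end{equation}
and let $\cK_n$ be its homology in the top degree $m=n$. Charlton, Radchenko and Rudenko \cite{CRR} conjecture that $\cK_n$ is the space of multiple polylogarithms of weight and depth $n$ on a torus whose arguments form a basis of the character lattice. Over a field the bar complex has no other homology \cite{MPW}. Over $\Z$ this is open, and it is closely related to the connectivity conjecture of Rognes. Put
\[P=\sum_{n,k\ge0}\dim(\cK_n\otimes\Sym^k\Q^n)_{\Gamma_n}\,x^{n+k}y^n,\]
and let $P_0$ be the sum of the terms with $k=0$. Our second result is proved in Section 4.4.

\begin{theorem}\label{second}
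Assume that for every $n$ the complex \eqref{bar} has homology only in degree $n$. Then $P/P_0$ is the Broadhurst--Kreimer series \eqref{BK}.
\end{theorem}

The closest earlier work in method is Deng's recent proof \cite{De} of the Church--Farb--Putman conjecture, a vanishing theorem for trivial coefficients. He combines Franke's theorem, the weight bounds of Chenevier and Lannes, a weighted count of Harish-Chandra parameters and a study of cuspidal constant terms, and we use the same ingredients. In our case there are non-zero classes in the range $d<n$ for arbitrarily large $n$ coming from $\cB^0$, and they have to be divided out first. We do not use Deng's theorem itself.

The paper is arranged in three further sections. Section 2 proves the freeness. Section 3 identifies the dimension of $\oB^k$ with the contribution of the cuspidal supports which we call connected. Section 4 bounds the degrees in which connected supports contribute, and proves the two theorems.

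\section{The Steinberg homology as a Hopf module}

\subsection{The product and the coproduct}

In this subsection, we add polynomial coefficients to the construction of Ash, Miller and Patzt \cite{AMP}.

Let $L$ be a lattice of rank $n$. The space $\Sh_d(L)$ is spanned over $\Q$ by alternating symbols $[l_1,\ldots,l_{n+d}]$ in lines of $L_\Q$, a symbol being zero unless its lines span $L_\Q$. With the alternating sum of omissions as differential, $\Sh_\bullet(L)$ is a resolution of $\St(L)$ \cite{LS,AGM}. It is a projective resolution over $\Q[\GL(L)]$, because a finite spanning set of lines has finite stabilizer. Hence $\bigoplus_k\cB^k$ is the homology of
\[B=\bigoplus_{k\ge0}B^k,\qquad B^k=\bigoplus_{n\ge0}\big(\Sh_\bullet(\Z^n)\otimes\Sym^k\Q^n\big)_{\Gamma_n}.\]
Every element of $\Sh_\bullet(L)\otimes\Sym L_\Q$, for any $L$, has a well-defined class in $B$. Concatenation of symbols on $L_1\oplus L_2$, together with multiplication of polynomials, makes $B$ a differential graded algebra. It is graded-commutative for the degree $n+d$.

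For a direct summand $U\subset L$, define
\[\Delta_U\big([l_1,\ldots,l_m]\otimes f\big)=\pm\,[\,l_i : l_i\subset U_\Q\,]\otimes\big([\,\bar l_i: l_i\not\subset U_\Q\,]\otimes\bar f\,\big).\]
Here the first factor is a symbol on $U$, the bars denote images on $L/U$, and the sign is that of the permutation of the lines. This vanishes unless $U_\Q$ is spanned by some of the $l_i$. Therefore $\Delta=\sum_U\Delta_U$ defines a map $B\to B^0\otimes B$.

\subsection{Freeness}

We now deduce the first assertion of Theorem \ref{main}.

\begin{proposition}\label{free}
There is an isomorphism $\cB^k\cong\cB^0\otimes\oB^k$ of bigraded $\cB^0$-modules.
\end{proposition}

\begin{proof}
Each $\Delta_U$ commutes with the omission of a line, so $\Delta$ is a chain map. It is counital. It is coassociative, since both iterates are the same sum over flags $U\subset U'\subset L$. If all lines of a symbol lie in $L_{1,\Q}\cup L_{2,\Q}$, then every summand of $L_1\oplus L_2$ spanned by some of them has the form $U_1\oplus U_2$. Hence $\Delta$ is multiplicative. It follows that $\cB^0$ is a connected graded Hopf algebra and that $\cB^k$ is a Hopf module over it. The fundamental theorem of Hopf modules \cite[Theorem 4.1.1]{Sw} gives the claim.
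\end{proof}

\section{The decomposition by cuspidal support}

\subsection{Cuspidal supports and cohomology}

In this subsection, we fix our normalizations and collect the known results which we need. All automorphic forms are right invariant under $\GL_n(\widehat\Z)$ and finite under $\mathrm O(n)$. We impose no central character. Normalized parabolic induction is written $\times$, and for an automorphic representation $\Pi$ we put $\widetilde\Pi=\Pi\otimes\C[\log|\det|]$.

A \emph{block} is a cuspidal representation $\pi$ of some $\GL_r$, of level one and not necessarily unitary, whose infinitesimal character is a set $T(\pi)$ of $r$ distinct integers. We call $r$ its rank and the elements of $T(\pi)$ its entries. Their mean is the centre $c(\pi)$, and $\max T(\pi)-\min T(\pi)$ is the width. The blocks of rank one are the characters $\chi_x=|\cdot|^x$, and we identify $\chi_x$ with $x\in\Z$. Blocks of rank at least two are called \emph{proper}. The following facts are known.

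\begin{enumerate}
\item[(C1)] (Clozel's purity lemma \cite{Cl}.) The component $\pi_\infty$ is induced from $\lfloor r/2\rfloor$ discrete series of $\GL_2(\R)$ and, if $r$ is odd, one character, all with centre $c(\pi)$. In particular $T(\pi)$ is symmetric about $c(\pi)$.
\item[(C2)] (Chenevier--Lannes \cite[Theorem F]{CL}.) The width is at least $11$ for $r=2$, at least $22$ for $r=3$, at least $19$ for $r=4$, and at least $23$ for $r\ge5$. If $r=4$ and the width is $19$, the two middle entries differ by $7$.
\end{enumerate}

Let $S=\{s_1>\cdots>s_n\}\subset\Z$. A \emph{support} on $S$ is a set $\varphi$ of blocks whose sets of entries partition $S$. We write $\cA_\varphi$ for the space of automorphic forms on $\GL_n$ with cuspidal support $\varphi$. Let $F_S$ be the algebraic representation with highest weight $(s_i-n+i)_i$, so that $F_S\otimes|\det|^{(n-1)/2}$ has infinitesimal character $S$. For a module $X$ with generalized infinitesimal character $S$ and for $\epsilon\in\Z/2$, we set
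\[\cH^\epsilon_d(X)=H^{\binom n2-d}\big(\mathfrak{gl}_n,\mathrm O(n);X\otimes F_S^\vee\otimes|\det|^{-(n-1)/2}\otimes\sgn(\det)^{\epsilon+n-1}\big).\]
Here $d$ may be negative. Franke's theorem \cite[Theorem 18]{Fr}, the decomposition by cuspidal support \cite{FS,MW2} and Borel--Serre duality give
\begin{equation}\label{franke}
H_d(\Gamma_n,\St_n\otimes F_S\otimes{\det}^\epsilon)\otimes\C\cong\bigoplus_{\varphi\text{ on }S}\cH^\epsilon_d(\cA_\varphi).
\end{equation}
(The automorphism $g\mapsto{}^tg^{-1}$ exchanges $F_S$ and $F_S^\vee$.) The group $\cB^k_{n,d}$ corresponds to $\epsilon=0$ and
\[S_{n,k}=\{0,1,\ldots,n-2\}\cup\{n-1+k\}.\]

\begin{lemma}\label{ind}
Let $S=S_1\sqcup\cdots\sqcup S_t$, and let $X_j$ have generalized infinitesimal character $S_j$. Put $m_j=\sum_{i>j}|S_i|$. Let $\iota$ be the number of pairs $(a,b)\in S_i\times S_j$ with $i<j$ and $a<b$. Then
\[\cH^\epsilon_d(X_1\times\cdots\times X_t)\cong\bigoplus_{d_1+\cdots+d_t+\iota=d}\ \bigotimes_j\cH^{\epsilon+m_j}_{d_j}(X_j).\]
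\end{lemma}

\begin{proof}
This is \cite[III.3.3]{BW} in our normalization. Let $\mathfrak n$ be the nilradical of the parabolic subalgebra and put $m_j'=\sum_{i<j}|S_i|$. By Kostant's theorem, exactly one constituent of $H_*(\mathfrak n,F_S)$ has the required infinitesimal character. It is $\bigotimes_j(F_{S_j}\otimes\det^{-m_j'})$, and it lies in degree $\dim\mathfrak n-\iota$. Now use $\binom n2=\dim\mathfrak n+\sum_j\binom{|S_j|}2$ for the degrees and $n+m_j'\equiv|S_j|+m_j\pmod2$ for the signs.
\end{proof}

An interval $C$ of $m$ integers is a support, consisting of characters, and $F_C=\det^{\min C}$. We call the pair $(C,\epsilon)$ \emph{twisted} if $\min C+\epsilon$ is odd. By \eqref{franke}, the groups $\cH^\epsilon_d(\cA_C)$ are direct summands of the cohomology of $\SL_m(\Z)$. For $m\ge3$ and $d\le2$ one has $H^{\binom m2-d}(\SL_m(\Z),\Q)=0$ \cite{LS,CP,BMPSW}. Together with the cases $m=1,2$, this gives:

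\begin{enumerate}
\item[(C3)] $\cH^\epsilon_d(\cA_C)=0$ for $d<0$. In the twisted case it is zero for $d<\delta(m)$, where $\delta(1)=\infty$, $\delta(2)=1$ and $\delta(m)=3$ for $m\ge3$.
\end{enumerate}

A \emph{link} of $\varphi$ is a pair $\{\pi,\pi|\cdot|\}\subset\varphi$, and $\pi$ is its lower member. A \emph{segment} is a subset $\Pi=\{\pi,\pi|\cdot|,\ldots,\pi|\cdot|^{m-1}\}$ of $\varphi$. By M\oe glin and Waldspurger \cite{MW}, the representations in the discrete spectrum correspond to segments. We use the same letter for both, and write $c(\Pi)$ for the mean of all entries. Put $\nu(r)=\lfloor(r-2)^2/4\rfloor$.

\begin{lemma}\label{speh}
Let $\Pi$ be a segment of $m$ blocks of rank $r$, and suppose $\cH^\epsilon_d(\widetilde\Pi)\ne0$. Then
\[d\ge m\,\nu(r)+\binom m2\binom r2-(m-1).\]
If $r=1$ and $(\Pi,\epsilon)$ is twisted, then $d\ge1$.
\end{lemma}

\begin{proof}
Write $r=2h+\eta$ with $\eta\in\{0,1\}$. The component $\Pi_\infty$ is cohomologically induced from a character of $\GL_m(\C)^h\times\GL_m(\R)^\eta$. The factor $\C[\log|\det|]$ removes the cohomology of the centre. By \cite{Sp,VZ} the cohomology therefore vanishes above the degree
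\[\frac12\Big(\binom{rm+1}2+hm^2+\eta\binom{m+1}2\Big)-1.\]
Subtracting this from $\binom{rm}2$ gives the stated bound.

In the twisted case with $r=1$ the cohomology is $H^*(\mathfrak{sl}_m,\mathrm O(m);\sgn(\det)^m)$. It is zero for odd $m$. For even $m$ it is an exterior algebra on generators of degrees $5,9,\ldots,2m-3$, whose top degree is $\binom m2-1$.
\end{proof}

\subsection{Franke's filtration and constant terms}

The bounds of Lemma \ref{speh} alone are too weak for Theorem \ref{main}. In this subsection, we regroup the steps of Franke's filtration so that (C3) can be used as well.

For an ordering $\omega=(\pi_1,\ldots,\pi_t)$ of $\varphi$ and $\phi\in\cA_\varphi$, let $\phi_\omega\in\widetilde\pi_1\times\cdots\times\widetilde\pi_t$ be the corresponding cuspidal component of the constant term of $\phi$. Let $\asc(\omega)$ be the set of links whose lower member comes first in $\omega$. If $\cU$ is a family of sets of links which is closed under enlargement, then
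\[\cA_\varphi(\cU)=\{\phi\in\cA_\varphi\mid\phi_\omega=0\text{ whenever }\asc(\omega)\notin\cU\}\]
is a submodule. When $\cU$ consists of the sets containing $G$, we denote it by $\cA_\varphi^G$. For $C\subset\varphi$, the notation $\cA^G_C$ refers to the links of $G$ lying in $C$.

A set $G$ of links divides $\varphi$ into segments, namely its connected components.

\begin{definition}
An ordering $o=(\Pi_1,\ldots,\Pi_t)$ of the segments of $G$ is admissible if the following holds whenever $i<j$ and $c(\Pi_i)<c(\Pi_j)$. No link joins $\Pi_i$ to $\Pi_j$, and the global intertwining operator $\Pi_j|\cdot|^s\times\Pi_i\to\Pi_i\times\Pi_j|\cdot|^s$ is holomorphic and invertible at $s=0$.
\end{definition}

Put $X_o=\widetilde\Pi_1\times\cdots\times\widetilde\Pi_t$. Let $\omega(o)$ be the ordering of $\varphi$ obtained by writing each segment in increasing order. If $o$ is admissible, then $\asc(\omega(o))=G$. A form in a discrete representation has only one non-zero cuspidal component, namely the increasing one. This embeds $X_o$ into the target of $\phi\mapsto\phi_{\omega(o)}$.

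\begin{proposition}\label{filt}
Let $G$ be a minimal member of $\cU$, and let $o$ be an admissible ordering of its segments. Then $\phi\mapsto\phi_{\omega(o)}$ induces an isomorphism
\[\cA_\varphi(\cU)/\cA_\varphi(\cU\setminus\{G\})\cong X_o.\]
\end{proposition}

\begin{proof}
For each set $G'$ of links choose an ordering $o(G')$ with weakly decreasing centres. For $f\in X_{o(G')}$ let $\Eis(f)$ be the main value of its Eisenstein series, that is, the constant Laurent coefficient along a fixed generic line through the point of evaluation. Franke's description of the graded pieces of his filtration \cite[Theorem 14]{Fr} shows that every $\phi\in\cA_\varphi$ can be written as $\sum_{G'}\Eis(f_{G'})$ with $f_{G'}\in X_{o(G')}$.

By the formula for constant terms \cite[II.1.7]{MW2}, the component $\Eis(f_{G'})_\omega$ vanishes unless $\omega$ is a shuffle of the increasing segments of $G'$, that is, unless $\asc(\omega)\supset G'$. Since the blocks are distinct, each shuffle comes from a single Weyl group element. In particular the component at $\omega(o(G'))$ is $f_{G'}$. So if $G'$ is minimal with $f_{G'}\ne0$, then $\phi_{\omega(o(G'))}=f_{G'}\neq0$. This proves that each map $\Eis$ is injective and that
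\[\cA_\varphi(\cU)=\bigoplus_{G'\in\cU}\Eis(X_{o(G')})\]
as vector spaces.

For $\phi\in\cA_\varphi(\cU)$, only the term $f_G$ contributes to $\phi_{\omega(o)}$. It does so through the intertwining operator from $X_{o(G)}$ to $X_o$, which is a product of exchanges of adjacent segments. Each exchange is holomorphic and invertible, by admissibility if the centres differ and by unitarity if they are equal. The resulting map is triangular for the degree in the logarithms, with invertible diagonal. Hence it is bijective.
\end{proof}

\begin{proposition}\label{group}
Let $G_0\subset\cL$ be sets of links. Suppose that for each $G$ with $G_0\subset G\subset\cL$ we have an ordered partition $\varphi=C_1\sqcup\cdots\sqcup C_t$ with the following properties.
\begin{enumerate}
\item[{\rm(a)}] The links joining different parts are exactly those in $\cL\setminus G$.
\item[{\rm(b)}] For every $G'$ with $G'\cap\cL=G$, listing the segments of $G'$ part by part, and by weakly decreasing centre within each part, gives an admissible ordering.
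\end{enumerate}
Then $\cA^{G_0}_\varphi$ has a finite filtration with graded pieces $\cA^G_{C_1}\times\cdots\times\cA^G_{C_t}$, one for each $G$. The piece for $G_0$ is a quotient, and the piece for $\cL$ is a submodule.
\end{proposition}

\begin{proof}
List the sets $G$ as $G_0,G_1,\ldots$ by increasing cardinality. Let $\cU_i$ consist of the $G'$ with $G'\cap\cL\in\{G_i,G_{i+1},\ldots\}$. Fix $G=G_i$ and consider the component
\[\cA_\varphi(\cU_i)\longrightarrow\cA_{C_1}\times\cdots\times\cA_{C_t}\]
of the constant term. The cuspidal components of the image of $\phi$ are the $\phi_\omega$ for which $\omega$ lists the parts in order. By (a) and (b), such an $\omega$ satisfies $\asc(\omega)\cap\cL\subset G$. Hence the map kills $\cA_\varphi(\cU_{i+1})$ and takes values in $\cA^G_{C_1}\times\cdots\times\cA^G_{C_t}$.

Filter both $\cA_\varphi(\cU_i)/\cA_\varphi(\cU_{i+1})$ and this target by the vanishing of cuspidal components, removing the sets $G'$ with $G'\cap\cL=G$ one at a time by increasing cardinality. Apply Proposition \ref{filt} to $\varphi$ and to each $C_j$, and use the exactness of induction. On both sides the graded piece for $G'$ is identified with $X_o$ by taking the component at $\omega(o)$, where $o$ is the ordering in (b). So the map is an isomorphism on graded pieces.
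\end{proof}

\begin{example}\label{cut}
Let $C$ be an interval, $G$ a set of its links, and $\ell\in G$. Cutting at $\ell$ gives an upper interval $C_+$ and a lower interval $C_-$. With $G_0=G\setminus\{\ell\}$, Proposition \ref{group} gives an exact sequence
\[0\longrightarrow\cA_C^G\longrightarrow\cA_C^{G_0}\longrightarrow\cA^{G_0}_{C_+}\times\cA^{G_0}_{C_-}\longrightarrow0 .\]
Thus $\cH^\epsilon_d$ of the left term vanishes if $\cH^\epsilon_d$ of the middle term and $\cH^\epsilon_{d+1}$ of the right term do. By (C3), Lemma \ref{ind} and induction, $\cH_d^\epsilon(\cA_C^G)=0$ for $d<-|G|$. If $(C,\epsilon)$ is twisted, so are the two factors in Lemma \ref{ind}. In that case
\[\cH^\epsilon_d(\cA_C^{\{\ell\}})=0\quad\text{for }d<\min\big(\delta(|C|),\ \delta(|C_+|)+\delta(|C_-|)-1\big).\]
\end{example}

The next lemma provides admissible orderings. Its last hypothesis is needed because a central $L$-value may vanish.

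\begin{lemma}\label{swap}
Let $J=\{a,\ldots,b\}$ be a segment of characters and $\Pi$ a segment of proper blocks, with disjoint entries. Suppose that $a-\frac12\ne c(\pi)\ne b+\frac12$ for every $\pi\in\Pi$, and that every $\pi\in\Pi$ has as many entries above $J$ as below $J$. Then the intertwining operators exchanging $J$ and $\Pi$ are holomorphic and invertible at $s=0$.
\end{lemma}

\begin{proof}
The operator on $J|\cdot|^s\times\Pi$ is the restriction of a product of the operators on $\chi_{x+s}\times\pi$, for $x\in J$ and $\pi\in\Pi$. Put $c=c(\pi)$, and let $L$ be the completed standard $L$-function of the contragredient of $\pi|\cdot|^{-c}$. On forms of level one, the operator for $(x,\pi)$ is a non-zero constant times
\[\frac{L(x-c+s)}{L(x-c+s+1)}\,N(s),\]
where $N(s)$ is the normalized archimedean operator.

By (C1), $N(s)$ is a product of normalized operators for $\chi_{x+s}\times D$, where $D$ is a discrete series whose entries satisfy $u<x<v$. The representation $\chi_x\times D$ is irreducible. Indeed, a further constituent of the standard module would have a Langlands exponent of strictly smaller norm \cite[IV.4.13]{BW}. For the infinitesimal character $\{u,x,v\}$, the squared norm of an exponent is $u^2+x^2+v^2-g^2/2$, where $g$ is the difference of the entries of the discrete series factor, or $0$ if there is none. This is smallest for $g=v-u$. The normalized operator in the dominant direction is holomorphic and non-zero, hence invertible, and the operator in the other direction is its inverse. So $N(s)$ is holomorphic and invertible at $0$.

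The product of the scalar factors over $x\in J$ is $L(a-c+s)/L(b+1-c+s)$. The function $L$ is entire. By \cite{JS} and the functional equation it has no zero in $\frac12\Z\setminus\{\frac12\}$. Since $a-c\ne\frac12$ and $b+1-c\ne\frac12$, the quotient is finite and non-zero at $s=0$.
\end{proof}

\subsection{Connected supports}

In this subsection, we locate $\oB^k$ in the decomposition \eqref{franke}. From now on $k\ge1$.

\begin{definition}
A support on $S_{n,k}$ is connected if there is no $j$ with $1\le j\le n-1$ such that $\{0,\ldots,j-1\}$ is a union of sets $T(\pi)$.
\end{definition}

\begin{proposition}\label{conn}
We have $\dim\oB^k_{n,d}=\sum_\varphi\dim\cH^0_d(\cA_\varphi)$, where $\varphi$ runs over the connected supports on $S_{n,k}$.
\end{proposition}

\begin{proof}
Given a support $\varphi$ on $S_{n,k}$, take the largest $j\in\{0,\ldots,n-1\}$ such that $\{0,\ldots,j-1\}$ is a union of sets $T(\pi)$. Let $\varphi''$ consist of these blocks and $\varphi'$ of the others. Then $\varphi'$ is the translate by $j$ of a connected support $\psi$ on $S_{n-j,k}$, and every pair $(\psi,\varphi'')$ arises exactly once.

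A link between $\varphi'$ and $\varphi''$ could only be $\{\chi_{j-1},\chi_j\}$. Since $k\ge1$, we would then have $j\le n-2$, and $j$ would not be maximal. So there is no such link, and Proposition \ref{group} with $\cL=\emptyset$ gives $\cA_\varphi\cong\cA_{\varphi'}\times\cA_{\varphi''}$. In Lemma \ref{ind} we have $\iota=0$, and the sign of the first factor is $j$. This sign cancels the factor $\det^j$ caused by the translation. Therefore
\[\cH^0_*(\cA_\varphi)\cong\cH^0_*(\cA_\psi)\otimes\cH^0_*(\cA_{\varphi''}).\]
By \eqref{franke}, the Poincar\'e series of $\cB^k$ is thus the product of that of $\cB^0$ and that of the connected supports. Compare this with Proposition \ref{free}.
\end{proof}

\section{The contribution of connected supports}

\subsection{A lower bound for the degree}

In this subsection, we bound $d-n$ from below in terms of the positions of the entries. Let $\varphi$ be a connected support on $S_{n,k}$ with $n\ge2$. The block containing $n-1+k$ is proper, and we call it the \emph{top block}. It belongs to no link, since $k\ge1$.

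For an integer $x\notin T(\pi)$, let $\kappa_\pi(x)$ be the smaller of the numbers of entries of $\pi$ above and below $x$. Define $\kappa_\Pi(x)$ for segments in the same way. By a \emph{run} we mean a maximal interval $I$ of characters in $\varphi$. The functions $\kappa_\pi$ are constant on a run, and we put $\kappa(I)=\sum_\pi\kappa_\pi(I)$, summed over the proper blocks. Connectedness gives $\kappa(I)\ge1$. For a run of length $m$, set
\[s(I)=\begin{cases}
1&\text{if }\kappa(I)=1,\ m\le4,\\
3&\text{if }\kappa(I)=1,\ m\ge5,\\
\max(1,m-2)&\text{if }\kappa(I)=2,\\
(\kappa(I)-2)m+1&\text{if }\kappa(I)\ge3.
\end{cases}\]
For a proper block of rank $r$ put $e(\pi)=\nu(r)-r$. Its values for $r=2,\ldots,7$ are $-2,-3,-3,-3,-2,-1$, and $e(\pi)\ge1$ for $r\ge8$.

For two proper blocks, count the pairs $(a,b)\in T(\pi)\times T(\pi')$ with $a<b$ and those with $a>b$, and let $\cro(\pi,\pi')$ be the smaller number. Put $w(\pi,\pi')=\cro(\pi,\pi')-1$ if the blocks form a link, and $w(\pi,\pi')=\cro(\pi,\pi')$ otherwise. The entries of two blocks of rank $r$ in one segment interlace, so that $\cro(\pi,\pi')=\binom r2$ for them.

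\begin{proposition}\label{bound}
If $\cH^0_d(\cA_\varphi)\ne0$, then
\[d-n\ge\Sigma(\varphi):=\sum_\pi e(\pi)+\sum_{\{\pi,\pi'\}}w(\pi,\pi')+\sum_Is(I),\]
where $\pi,\pi'$ run over the proper blocks and $I$ over the runs.
\end{proposition}

\begin{proof}
Call a run \emph{long} if $\kappa(I)\le2$ and $|I|\ge4$. Call a link $\{x,x+1\}$ in a run \emph{central} if $x+\frac12$ is the centre of a proper block. A run $I$ has at most $\kappa(I)$ central links. Let $\cL$ consist of all links except the non-central links of long runs.

For $G\subset\cL$, remove $\cL\setminus G$ from the set of all links. Take as parts the connected components of what remains, ordered by weakly decreasing centre. Condition (a) of Proposition \ref{group} is clear, and we check (b).

Two segments can be out of order only if one is a segment $J=\{a,\ldots,b\}$ inside a part $C$ of a long run $I$, and the other is a segment $\Pi$ of proper blocks. In that case
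\begin{equation}\label{between}
c(J)<c(\Pi)\le c(C)\qquad\text{or}\qquad c(C)\le c(\Pi)<c(J).
\end{equation}
In particular $\min C<c(\Pi)<\max C$. By (C2), a proper block with centre within $\frac32$ of $c(\Pi)$ has entries on both sides of $I$. Since $\kappa(I)\le2$, the segment $\Pi$ has at most two blocks. Every $\pi\in\Pi$ therefore satisfies
\begin{equation}\label{inside}
\min C-\tfrac12<c(\pi)<\max C+\tfrac12 .
\end{equation}
By symmetry, $\pi$ has as many entries above $J$ as below $J$. If $c(\pi)=b+\frac12$, then \eqref{inside} shows that $\{b,b+1\}$ is a central link inside $C$. It then belongs to $G$, so the segment $J$ cannot end at $b$. Hence $c(\pi)\ne b+\frac12$, and likewise $c(\pi)\ne a-\frac12$. Lemma \ref{swap} now gives (b).

By Proposition \ref{group}, some graded piece has $\cH^0_d\ne0$. Its factors are the modules $\cA^G_C$ for the parts $C$ of long runs, and modules $\widetilde\Pi$ for the other parts, which are segments. (For a segment with all its links in $G$, Proposition \ref{filt} gives $\cA^G_\Pi\cong\widetilde\Pi$.) We apply Lemma \ref{ind} and distribute the terms of $d-n=\sum_jd_j+\iota-n$.

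Consider first the proper segments, with their ranks and the pairs between them counted in $\iota$. By Lemma \ref{speh} they contribute at least $\sum e(\pi)+\sum w(\pi,\pi')$. Pairs of characters contribute nothing to $\iota$.

Next let $I$ be a run of length $m$. Put $\gamma=\sum_\Pi\kappa_\Pi(I)$, summed over the proper segments, so that $\gamma\ge\kappa(I)$. The entries of $\Pi$ are symmetric about its centre, and the parts are ordered by their centres. Hence each element of $I$ lies in exactly $\gamma$ of the pairs counted in $\iota$. The contribution of $I$ is therefore
\[(\gamma-1)m+\sum_{C\subset I}d_C,\]
where $C$ runs over the parts of $I$. There are $\min C$ entries below $C$, so the number of entries in the parts following $C$ is congruent to $\min C+\gamma$ modulo $2$. Thus $C$ is twisted exactly when $\gamma$ is odd. It remains to check that the contribution is at least $s(I)$.

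Suppose $I$ is not long. By Lemma \ref{speh}, a part $C$ contributes at least $1$ if $\gamma=1$, and at least $(\gamma-2)|C|+1$ if $\gamma\ge2$. The sum is at least $s(I)$.

Suppose $I$ is long and $\gamma\ge2$. At most two links of $G$ lie in $I$, so $\sum d_C\ge-2$ by Example \ref{cut}. The contribution is at least $m-2\ge s(I)$.

Finally, suppose $I$ is long and $\gamma=1$. If it has no central link, it contributes at least $\delta(m)=3$. Otherwise it has exactly one, which cuts it into lengths $m_1$ and $m_2$. Whether or not this link lies in $G$, (C3) and Example \ref{cut} give the bound $\min(3,\delta(m_1)+\delta(m_2)-1)$. This is at least $1$ for $m=4$, and it equals $3$ for $m\ge5$.
\end{proof}

\subsection{Counting the entries}

The terms $e(\pi)$ are negative for small rank. In this subsection, we use (C2) to show that the other terms make up for them.

\begin{proposition}\label{count}
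We have $\Sigma(\varphi)\ge0$, unless the top block has rank two and is the only proper block.
\end{proposition}

\begin{proof}
We share out $\sum w+\sum s$ among the proper blocks. Put
\[\sigma(m)=\tfrac12\min\big(6,\max(1,m-2)\big).\]
A proper block $\pi$ receives $\kappa_\pi(I)\sigma(|I|)$ from each run $I$. It also receives $\frac12\kappa_\pi(x)$ from each entry $x$ of another proper block, except that two linked blocks of rank two give nothing to each other.

This does not exceed what is available. The definition of $s$ gives $s(I)\ge\kappa(I)\sigma(|I|)$. We always have $\sum_{x\in T(\pi')}\kappa_\pi(x)\le\cro(\pi,\pi')$. For linked blocks of rank $r\ge3$ the left side is $\lfloor r^2/4\rfloor$, which is at most $\binom r2-1$. Hence $\Sigma(\varphi)\ge\sum_\pi\beta(\pi)$, where $\beta(\pi)$ is $e(\pi)$ plus the amount received by $\pi$.

A \emph{gap} of $\pi$ is the set of integers strictly between two consecutive entries. Every gap lies in $S_{n,k}$, except the highest gap of the top block. Consider $l$ consecutive integers in a gap which are made up of $t$ whole runs and $u$ entries of proper blocks, all of which give to $\pi$. Let $\kappa_\pi\cdot j/2$ be the amount they give. If $j\le5$, then each of the runs has length at most $2\sigma+2$, so $l\le j+2t$. Also $u\ge t-1$ and $t+u\le j$. Thus $l\le j+2\lfloor(j+1)/2\rfloor$. So they give at least $\kappa_\pi f(l)$, where
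\[\begin{array}{c|ccccccc}
l&0&1,2,3&4&5,6,7&8&9,10,11&\ge12\\\hline
f(l)&0&\frac12&1&\frac32&2&\frac52&3
\end{array}\]

We claim that a block of rank $r\ge3$ has $\beta\ge-\frac12$ if it is the top block, and $\beta\ge1$ otherwise. This is clear for $r\ge8$. For the other ranks we use (C1) and (C2).

For $r=3$ there are two gaps, of length at least $10$. The block receives at least $\frac52$ if it is the top block, and at least $5$ otherwise.

For $r=4$ the gaps have lengths $p,q,p$ with $2p+q\ge16$, and $\kappa_\pi=1,2,1$. The table gives $f(p)+f(q)\ge2$. So a block other than the top block receives at least $4$. The top block receives at least $f(p)+2f(q)$. This is at least $\frac52$ if $q\ge1$, and also if $q=0$, since then $p\ge9$ by (C2).

For $r=5$ the lengths are $p,q,q,p$ with $p+q\ge10$, and $\kappa_\pi=1,2,2,1$. Again $f(p)+f(q)\ge2$. The top block receives at least $f(p)+4f(q)\ge\frac52$, and any other block at least $4$.

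For $r=6,7$ the three lowest gaps have lengths with $p+q+p'\ge9$, and $\kappa_\pi=1,2,3$. Hence $f(p)+f(q)+f(p')\ge\frac32$. The top block receives at least $\frac32$, and any other block at least $3$. This proves the claim.

Now let $\pi$ have rank two and not be the top block. Its gap has length at least $10$. A block linked to $\pi$ occupies the first or the last place of this gap. Since $f(8)=2$ and $f(9)=\frac52$, we have $\beta(\pi)\ge0$, and $\beta(\pi)\ge\frac12$ if $\pi$ lies in at most one link.

As $\Sigma(\varphi)$ is an integer, it suffices to show that $\Sigma(\varphi)>-1$. This is now proved if the top block has rank at least three. So let it have rank two, and suppose there is another proper block. By connectedness, some other proper block has an entry in the gap of the top block. Hence the top block has $\beta\ge-\frac32$. The other blocks have total $\beta\ge1$ if one of them has rank at least three. The same holds if at least two of them have rank two, since two of those lie in at most one link each.

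It remains to treat the case of exactly two proper blocks, both of rank two. Then $w\ge1$. The gap of the block which is not the top block contains at least nine characters, forming at most two runs. One of these has length at least five, and so has $s\ge3$. Thus $\Sigma(\varphi)\ge-4+1+3=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to compute the supports not covered by Proposition \ref{count}.

\begin{proof}[Proof of Theorem \ref{main}]
The freeness is Proposition \ref{free}. For $n=1$ the group $\oB^k_{1,d}=H_d(\{\pm1\},\Sym^k\Q)$ is as stated.

Let $n\ge2$ and $d<n$. By Propositions \ref{conn}, \ref{bound} and \ref{count}, we need only consider
\[\varphi=\{\pi\}\sqcup I,\qquad T(\pi)=\{0,n-1+k\},\qquad I=\{1,\ldots,m\},\quad m=n-2.\]
The blocks $\pi$ correspond to the normalized Hecke eigenforms in $\cS_{n+k}$. If $m\ge5$, then $\Sigma(\varphi)=-2+3>0$, so there is no contribution.

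Let $m\le4$. Then $c(\pi)\ge\frac{11}2>m$, and Proposition \ref{group} with $\cL=\emptyset$ gives $\cA_\varphi\cong\widetilde\pi\times\cA_I$. By the Eichler--Shimura isomorphism, $\cH^\epsilon_*(\widetilde\pi)$ is one-dimensional for either sign and is concentrated at $d=0$. Lemma \ref{ind}, with $\iota=m$, gives
\begin{equation}\label{arc}
\cH^0_d(\cA_\varphi)\cong\cH^0_{d-m}(\cA_I)\cong H_{d-m}(\Gamma_m,\St_m\otimes\det)\otimes\C .
\end{equation}
For the second isomorphism we used \eqref{franke} and the fact that, by (C2), $I$ carries no other support.

For $m=0$ this is one-dimensional at $d=0$. For $m=1$ it is zero. For $m=2$ it is $H^{3-d}(\Gamma_2,\C)$, which is one-dimensional for $d=3$ and zero otherwise. For $m=3,4$ it vanishes for $d<m+3$ by (C3). So each eigenform of weight $n+k$ contributes once for $(n,d)=(2,0)$ and once for $(n,d)=(4,3)$, and there is no other contribution.
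\end{proof}

\begin{example}
For $n\le4$, the non-zero groups $\cB^0_{n,d}$ are one-dimensional and lie at $(0,0)$, $(1,0)$, $(3,3)$ and $(4,3)$. For $2\le n\le5$, (C2) shows that the supports in \eqref{arc} are the only connected ones, and \eqref{arc} vanishes for odd $m$. So in these ranks we obtain the whole cohomology. For even $k\ge2$ and $n=3,4,5$, the groups \eqref{defB} vanish except in one degree:
\begin{align*}
\dim H^3(\Gamma_3,\Sym^k)&=\dim\cS_{k+2},\\
\dim H^3(\Gamma_4,\Sym^k\otimes\det)&=1+\dim\cS_{k+4},\\
\dim H^7(\Gamma_5,\Sym^k)&=1+\dim\cS_{k+2}+\dim\cS_{k+4}.
\end{align*}
The first two lines agree with \cite{G2} and \cite{Ho}. The summand $1$ in Horozov's formula has no counterpart in \eqref{BK}. It is the product of the class in $\cB^k_{1,0}$ with the class in $\cB^0_{3,3}$.
\end{example}

\subsection{Proof of Theorem \ref{second}}

In this subsection, we pass from $B$ to its Koszul dual. We give the part of $B$ of rank $n$ and homological degree $d$ the cohomological degree $n-d$.

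\begin{proof}[Proof of Theorem \ref{second}]
We have $\Sym(L_1\oplus L_2)=\Sym L_1\otimes\Sym L_2$. So the rank $n$ part of the bar construction of $B$ computes the hyperhomology of $\Gamma_n$ with coefficients in the complex \eqref{bar} tensored with $\Sym\,\Q^n$. By the hypothesis, its cohomology in degree $-j$ is $H_j(\Gamma_n,\cK_n\otimes\Sym\,\Q^n)$. This vanishes in positive degrees, and in degree $0$ it has the series $P$.

Take a minimal Sullivan model of $B$, graded by rank and by $k$. Its generators with $k=0$ form a minimal model of $B^0$. Let $B'$ be the quotient by these generators. By Proposition \ref{free} and the Eilenberg--Moore spectral sequence, $H(B')=\Q\oplus\bigoplus_{k\ge1}\oB^k$. The bar cohomology of a minimal algebra is the free graded-commutative algebra on the shifted generators. So the bar cohomology of $B$ is the tensor product of those of $B^0$ and $B'$. It follows that the bar cohomology of $B'$ vanishes in positive degrees and has the series $P/P_0$ in degree $0$.

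By homotopy transfer, its graded dual is the homology of a tensor algebra $\mathcal T$ with decomposable differential. The generators of $\mathcal T$ are dual to the spaces $\oB^k_{n,d}$, placed in homological degree $n-d-1$. By Theorem \ref{main} they form
\begin{itemize}
\item a space $O$ of degree $0$ with series $\mathbb Oy$,
\item a space $R$ of degree $1$ with series $\mathbb Sy^2$,
\item a space $E$ of degree $0$ with series $\mathbb Sy^4$,
\item a space $N$ in negative degrees.
\end{itemize}
The space $N$ has no part of rank at most three, because $d\le\binom n2$ and $H^0(\Gamma_3,\Sym^k)=0$. Hence the differential vanishes on $E$, and $O\oplus R$ generates a differential subalgebra $\mathcal T'$.

Give a generator of rank $n$ the filtration degree $\max(0,n-2)$. The differential strictly lowers this degree on $E\oplus N$. We obtain a spectral sequence, finite in each rank, which converges to $H(\mathcal T)$. Its first page is the free product of $H(\mathcal T')$ with the tensor algebra on $E\oplus N$.

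Suppose $H(\mathcal T')$ has a non-zero part of positive degree, and take the smallest rank in which this happens. In this rank, all classes of positive degree on the first page have filtration degree $0$. They can neither support nor receive a differential. This contradicts $H_{>0}(\mathcal T)=0$. So $H(\mathcal T')$ lies in degree $0$, and taking Euler characteristics shows that its series is $1/(1-\mathbb Oy+\mathbb Sy^2)$.

The first page now lies in degrees $\le0$. Its part of degree $0$ is the free product of $H_0(\mathcal T')$ with the tensor algebra on $E$, and it consists of permanent cycles. Its series is \eqref{BK}, which proves the theorem.
\end{proof}

\begin{remark}
Formula \eqref{arc} explains the exponent $4$ in \eqref{BK}. A cusp form can enclose an interval of $m$ characters, and this interval is then twisted by the determinant. The result lies in the range $d<n$ only if the interval carries a twisted class with $d\le1$. Apart from $m=0$, the only such class is the constant function on $\GL_2$.
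\end{remark}

\begin{remark}
Two problems separate these results from the Broadhurst--Kreimer conjecture for motivic multiple zeta values. One is the hypothesis of Theorem \ref{second}. The other is the comparison of the coinvariants of $\cK_n\otimes\Sym^k\Q^n$ with depth-graded multiple zeta values, for which the conjecture of \cite{CRR} is the natural first step. We solve neither of them here.
\end{remark}

\end{document}
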